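\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sN}{\mathsf N}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
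\DeclareMathOperator{\Ai}{Ai}
\title{Double-dimer loops in the Aztec diamond with\\
aperiodic isoradial weights converge to nested $\CLE_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Give the edge in column $i$ and row $j$ of the Aztec diamond of order $N$
the weight $|p_i-q_j|$, where the $4N$ parameters are arbitrary points of
four fixed intervals. No periodicity or limiting profile is assumed.
Uniformly in the parameters, the double-dimer loops that meet a compact
part of the liquid region converge, as whole curves, to an image of nested
$\CLE_4$. If the parameters take finitely many values with positive
frequencies, the full loop collection converges, up to and beyond the
arctic curve. Constant parameters give Li's theorem for the biased
diamond. Both results come from a criterion for general planar bipartite
graphs. The criterion also bounds arm probabilities, in the bulk and at
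the arctic curve, with the exponents of $\mathrm{SLE}_4$.
\end{abstract}

\section{Introduction}

Two independent perfect matchings of a planar bipartite graph form
doubled edges and disjoint loops. Kenyon predicted that these loops are
described in the scaling limit by the nested conformal loop ensemble
$\CLE_4$ of Sheffield and Werner~\cite{Sheffield,SW}. For the Aztec
diamond with vertical weight $a$ and horizontal weight $1$,
Li~\cite[Theorem~1.2]{Li} proved that the loops converge as curves to a
diffeomorphic image of $\CLE_4$. That model has one parameter, and the
proof diagonalizes its transfer matrix. We give every row and every
column its own parameter. The weights may then be periodic,
quasiperiodic, slowly varying or random.

On the square lattice, the homotopy classes of the loops relative to
finitely many points were identified by Kenyon~\cite{Kenyon},
Dub\'edat~\cite{Dubedat}, Basok and Chelkak~\cite{BC}, and Bai and
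Wan~\cite{BW}. Convergence as curves was obtained in the half-plane
in~\cite{HP}. Li~\cite{Li2} extended it to Temperleyan isoradial double
graphs; Section~1.7 of that paper also describes work of Goel on
square-lattice domains. These Temperleyan models have no frozen regions.

\subsection{The weighted diamond}

The Aztec diamond graph $G_N$ has the vertices
$(u,v)\in\{0,\dots,2N\}^2$ with $u+v$ odd. A vertex is black when $u$ is
even. Each square $[i-1,i]\times[j-1,j]$ has two vertices among its
corners, and we join them by an edge of weight $|p_i-q_j|$. Points with
$u+v$ even represent faces. Fix disjoint compact real intervals
$P_1<Q_1<P_2<Q_2$ and assume only that
\[
 p_i\in P_1,\quad q_i\in Q_1\quad(i\text{ odd}),\qquad
 p_i\in P_2,\quad q_i\in Q_2\quad(i\text{ even}).
\]
Up to gauge these are Kenyon's isoradial weights~\cite{Kenyon02}, or
Fock's weights in genus zero~\cite{BT}. If the parameters depend only on
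parity, the model is the biased diamond with
\[
 a^2=\frac{(q_1-p_1)(q_2-p_2)}{(p_2-q_1)(q_2-p_1)},
\]
and every $a>0$ occurs. Let $\mathcal L_N$ be the collection of
double-dimer loops, scaled by $1/(2N)$ into the square $[0,1]^2$.

\subsection{The liquid region}

Attach to $(u,v)$ the rational function
\begin{equation}\label{eq:E}
 E_{u,v}(z)=
 \frac{\prod_{i\le u,\ i\text{ odd}}(z-p_i)\prod_{i>u,\ i\text{ even}}(z-p_i)}
      {\prod_{j\le v,\ j\text{ odd}}(z-q_j)\prod_{j>v,\ j\text{ even}}(z-q_j)}.
\end{equation}
For $x=(s,y)\in[0,1]^2$ with $Ns,Ny\in\mathbb Z$, put
$S_x=N^{-1}\log E_{2Ns,2Ny}$, and interpolate linearly in $s$ and in $y$.
For each $\zeta$ in the upper half-plane $\HH$ there is exactly one
$x=\Psi_N(\zeta)$ with $S_x'(\zeta)=0$. The map $\Psi_N$ is a
homeomorphism onto an open set, the \emph{liquid region}
(Lemma~\ref{lem:psi}).

\subsection{The curve topology and main theorem}

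The distance between two loops is the infimum of their uniform distance
over reparametrizations of either orientation. Two loop collections are
\emph{$\varepsilon$-matched on a set $X$} if there is a partial one-to-one
pairing between them such that paired loops are at distance at most
$\varepsilon$, and every loop of diameter greater than $\varepsilon$ that
meets $X$ is paired. With $X$ the whole square, this describes the
topology $d_{\rm coll}$ of~\cite{Li}. From now on $\CLE_4$ denotes the
nested ensemble in $\HH$.

\begin{theorem}[Curve limit for arbitrary parameters]\label{thm:main}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item Let $\cK\subset\HH$ be compact and $\varepsilon>0$. There is $N_0$,
depending only on $\cK$, $\varepsilon$ and the four intervals, with the
following property. For $N\ge N_0$ and every choice of parameters,
$\mathcal L_N$ and $\Psi_N(\CLE_4)$ can be coupled so that they are
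$\varepsilon$-matched on $\Psi_N(\cK)$ with probability at least
$1-\varepsilon$.
\item Let $(p_i)$ and $(q_j)$ be fixed sequences taking finitely many
values, each with a positive limiting frequency. Then $\Psi_N$ converges
locally uniformly to a map $\Psi$ that extends to a homeomorphism from
the closed half-plane, including $\infty$, onto its image. Moreover
\[
 \mathcal L_N\Longrightarrow\Psi(\CLE_4)\qquad
 \text{in law for }d_{\rm coll}.
\]
\end{enumerate}
\end{theorem}

Part~(ii) contains the main theorem of~\cite{Li}. It needs no rate of
convergence of the frequencies. It therefore applies to almost every
realization of a finite-valued stationary ergodic environment, as well as
to periodic sequences. The arctic curve may have cusps.

\subsection{A criterion for general graphs}

Let $G$ run through a sequence of finite connected bipartite graphs,
drawn on the Riemann sphere, with positive weights and at least one
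perfect matching. Let $n\to\infty$ be the number of edges. Let $K$ be a
real Kasteleyn matrix with rows indexed by white vertices, and write
$K_e=K(w_e,b_e)$. Let $\mu(b,w)$ be the partition function of
$G\setminus\{b,w\}$ divided by that of $G$. For an oriented curve $I$, let
$\sigma_e(I)$ be its algebraic number of crossings of $e$, counted
positively when $w_e$ is on the left. We identify vertices with points
and write $v_+=v$, $v_-=\bar v$.

\begin{definition}[Cauchy type]\label{def:cauchy}
Let $U\supset\HH$ be an open subset of $\mathbb C$ such that $U\cap\RR$
is a nonempty interval. The sequence has \emph{Cauchy type in $U$} if for
each compact $\cK\subset U$ there are constants $c,C>0$ as follows. Put
$\delta=n^{-c}$. For large $n$ there are numbers $\alpha(v)>0$ and
$\phi(v)\in\mathbb C$, with $|\phi|\le\alpha$ and $\phi(v)=0$ for
$\Im v\le0$, such that (H1)--(H4) hold for all $\rho\in[\sqrt\delta,1]$.
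Here $\phi_+=\phi$, $\phi_-=\bar\phi$, and
$\ell_e=|K_e|\alpha(b_e)\alpha(w_e)$.
\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item Edges meeting $\cK$ are piecewise smooth and have diameter at most
$\delta$. Those meeting $\cK_-=\cK\cap\{\Im z\le0\}$ satisfy
$\sum\ell_e\le\delta$. With probability at least $1-e^{-1/\delta}$, no
loop meets $\cK_-$.
\item For $b,w\in\cK$ with $|b-w|\ge\rho$,
\[
 \Bigl|K^{-1}(b,w)-\sum_{s,t=\pm}\frac{\phi_s(b)\phi_t(w)}{b_s-w_t}\Bigr|
 \le C\rho^{-C}\delta\,\alpha(b)\alpha(w).
\]
\item Let $[a,a']\subset\{\Im z\ge0\}$ be a segment whose
$\rho$-neighborhood lies in $\cK$. This neighborhood contains a curve from
$a$ to $a'$ for which the sum of $\ell_e$ over all crossings is at most
$C\rho^{-C}$. Every initial piece $I$ of the curve, ending at $a''$,
satisfies
\[
 \Bigl|\sum_e\sigma_e(I)K_e\phi(w_e)\phi(b_e)-\frac{a''-a}{2\pi\ii}\Bigr|
 +\Bigl|\sum_e\sigma_e(I)K_e\bar\phi(w_e)\phi(b_e)\Bigr|
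 \le C\rho^{-C}\delta .
\]
\item For $b,w\in\cK$, $\mu(b,w)\le n^C\alpha(b)\alpha(w)$.
\end{enumerate}
\end{definition}

Endpoints of curves are always taken off the graph. Conditions (H2) and
(H3) are the usual output of a saddle-point analysis; compare the
embeddings with small origami map in~\cite{CLR}. Any positive power in
the error is enough. Condition (H4) allows any polynomial loss.

A \emph{traversal} of an annulus is a subarc of a loop that joins the two
boundary circles through the open annulus. Let $T(a;r,R)$ count the
traversals of $\{r<|z-a|<R\}$.

\begin{theorem}[Arm bounds and universality]\label{thm:general}
Suppose that the sequence has Cauchy type in $U$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item For compact $\cK\subset U$ and $j\ge1$ there are $C,\epsilon>0$ such
that, whenever $n^{-\epsilon}\le r<R$ and $B(a,R)\subset\cK$,
\[
 \PP\{T(a;r,R)\ge2j\}\le
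 \begin{cases}
  C(r/R)^{j^2/2},&B(a,R)\subset\HH,\ j\text{ even},\\
  C(r/R)^{j^2},&a\in\RR.
 \end{cases}
\]
\item For compact $\cK\subset\HH$, $\varepsilon>0$ and large $n$, the
loops and $\CLE_4$ can be coupled so that they are $\varepsilon$-matched
on $\cK$ with probability at least $1-\varepsilon$.
\end{enumerate}
\end{theorem}

The exponents are the interior and boundary $2j$-arm exponents of
$\mathrm{SLE}_4$~\cite{Wu}. We prove only the upper bounds. We also do not
treat weights with gaseous phases, or remove the polynomial rate from
Definition~\ref{def:cauchy}. For parameters with infinitely many values,
Theorem~\ref{thm:main} says nothing about loops that stay near the arctic
curve or outside it.

\subsection{Proof structure}

\paragraph{(A) Traversals as contour sums
(Sections~\ref{sec:expansions}--\ref{sec:currents}).}
We attach variables to the edges outside an annulus. The probability of
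$2j$ traversals is then bounded by a contour sum of a polynomial-valued
determinant $\cD$, which is discrete holomorphic and antisymmetric.

\paragraph{(B) Arm bounds (Section~\ref{sec:arms}).}
A first estimate bounds traversal counts by a small power of $n$. By
testing one matching against an unconditioned one, we transfer this bound
to $\cD$. We may then replace $\cD$ by a holomorphic function. Its double
zeros on the diagonals give the exponents.

\paragraph{(C) Curves (Section~\ref{sec:curves}).}
The four-arm exponent exceeds one, so no point of a fixed grid has four
arms. The homotopy class of a loop then determines it up to a small error.

\paragraph{(D) The diamond
(Sections~\ref{sec:diamond}--\ref{sec:global}).}
We verify Definition~\ref{def:cauchy} for arbitrary parameters, with
$U\cap\RR$ a piece of the arctic curve. The boundary two-arm bound
excludes long loops along that curve.

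\paragraph{Relation to earlier work.}
Marking deep arches goes back to~\cite{HP,Li}, where the marked states
are controlled through an explicit transfer matrix. The closest work to
Section~\ref{sec:currents} and Proposition~\ref{prop:first} is Part~I
of~\cite{Li2}. It also uses an annular polynomial, alternation of a
determinant, and local traversal counts, but it relies on the harmonic
functions of a Temperleyan graph. Propositions~\ref{prop:minors}
and~\ref{prop:annulus} replace these inputs, and they apply at a frozen
boundary. Section~\ref{subsec:punctures} follows
\cite[Sections~7--9]{Li}. The inverse formula in
Section~\ref{sec:diamond} is due to Boutillier and de
Tili\`ere~\cite{BT}.

\subsection{Notation}

In Sections~\ref{sec:expansions}--\ref{sec:arms} all disks and curves lie
in a compact set $\cK$, and (H1)--(H4) hold on a neighborhood of it. We
write $X\preceq Y$ for $X\le C\rho^{-C}Y$, with $C$ independent of $n$ and
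$\rho$ but possibly dependent on the number of variables. We take
$\rho=n^{-\epsilon}$, with $\epsilon$ so small that all the factors
$C\rho^{-C}$ that occur are at most $\delta^{-1/2}$. Fixed multiples and
powers of $\rho$ may be used in its place. For a disk $B=B(a,R)$, write
$\lambda B=B(a,\lambda R)$ and $T(B)=T(a;R/2,R)$.

\section{Expansions of discrete holomorphic functions}\label{sec:expansions}

A function $u$ on black vertices is \emph{discrete holomorphic} where
$Ku=0$, and one on white vertices where $uK=0$. For a set $X$, let $X^*$
be the union of $X_+=X\cap\{\Im z\ge0\}$ and its reflection in $\RR$. For
a curve $I$, let $I^*$ be the chain $I_+-\overline{I_+}$. A function
$\hat u$, holomorphic near $X^*$, is an \emph{expansion} of $u$ on $X$
with error $\theta$ if
\[
 \Bigl|u(v)-\sum_{s=\pm}\phi_s(v)\hat u(v_s)\Bigr|\le\theta\alpha(v),
 \qquad v\in X.
\]
Expansions in several variables are defined with products of these
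factors.

We call the curves of (H3) \emph{approximating curves}. To approximate a
circle, take a fine inscribed polygon, apply (H3) to the sides above
$\RR$, and keep the sides below $\RR$. The resulting closed curve can be
taken within $\rho/100$ of the circle, with $\sum_e|\sigma_e|\ell_e\preceq1$.

\begin{lemma}\label{lem:expansion}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item Let $u$ be discrete holomorphic within distance $\rho/10$ of a disk
or annulus $W$. Suppose $|u|\le\alpha$ on the edges crossed by the
approximation of $\partial W$. At distance at least $\rho$ inside $W$ we
have $|u|\preceq\alpha$, and $u$ has an expansion with
$|\hat u|\preceq1$ and error $\preceq\delta$. The expansion is a fixed
linear function of the boundary values.
\item Suppose $F(b;w)$ has an expansion on the $\rho$-neighborhood of an
approximating curve $I$, with $|\hat F|\preceq1$ and error
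$\preceq\delta$. Then
\[
 \Bigl|\sum_e\sigma_e(I)K_eF(b_e;w_e)
 -\frac1{2\pi\ii}\int_{I^*}\hat F(z;z)\,dz\Bigr|\preceq\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\chi$ be the winding number of the approximation of
$\partial W$. Then $\sigma_e=\chi(w_e)-\chi(b_e)$. For a function on black
vertices, applying $K^{-1}$ to $K(\chi u)$ gives
\begin{equation}\label{eq:cauchy}
 \chi(b)u(b)=-\sum_e\sigma_eK^{-1}(b,w_e)K_eu(b_e).
\end{equation}
Insert (H2) and put
$\hat u(z)=-\sum_{e,t}\sigma_eK_eu(b_e)\phi_t(w_e)/(z-(w_e)_t)$. The white
case is the same.

(ii) By (H1), the part below $\RR$ is negligible. On a curve from (H3),
the partial sums of $2\pi\ii\,\sigma_eK_e\phi(w_e)\phi(b_e)$, started at
$a$, are the vertices of a polygon. It has length $\preceq1$ and steps
$\preceq\delta$, and it follows $I$ within distance $\preceq\delta$.
Evaluate $\hat F$ on this polygon and its reflection. The terms with
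$\phi\phi$ and $\bar\phi\bar\phi$ are Riemann sums for the integral. The
two mixed terms are $\preceq\delta$ by summation by parts.
\end{proof}

The lemma holds for functions with values in a normed space, and it can
be applied to several variables in turn. The same is true of the next
lemma. Call a disk \emph{admissible} if it lies in $\HH$ or has its center
on $\RR$. For $\Im z\ge0$ and $s>0$, one of the disks $B(z,s/20)$ and
$B(\Re z,s/2)$ is admissible, lies in $B(z,s)$, and has $z$ in its
concentric quarter.

\begin{lemma}\label{lem:derivative}
Let $B$ be admissible with radius $r$, and let $F$ be holomorphic on
$B^*$. On $(\frac14B)^*$ we have
$|F|\le Cr^{-1}\sup_I|\int_{I^*}F\,dz|$, where $I$ runs over the segments
in $(\frac13B)_+$.
\end{lemma}

\begin{proof}
Let $P$ be a primitive of $F$. The function $P(z)-P(\bar z)$ is harmonic
on $B$, and it is odd under reflection if $B$ has a real center. Its
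increments are the integrals in question, and its Wirtinger derivatives
are $F(z)$ and $-F(\bar z)$. Apply the interior gradient estimate.
\end{proof}

\section{Minors, currents and marked arches}\label{sec:currents}

\subsection{Polynomial minors}

Fix an open annulus $W$. An edge is \emph{near} if it lies in $W$, and
\emph{far} otherwise. Let $K_\sx$ be $K$ with each far entry multiplied by
a variable $\sx_e$, and define $K_\sy$ in the same way. For $k$ black and
$k$ white vertices put
\begin{align*}
 \cM(b_1,\dots,b_k;w_1,\dots,w_k)
 &=\frac{\det K_\sx}{\det K}\det\bigl[K_\sx^{-1}(b_i,w_l)\bigr],\\
 \cD(b_1,\dots,b_k;w_1,\dots,w_k)
 &=\frac{\det K_\sx\det K_\sy}{(\det K)^2}
   \det\bigl[(K_\sx^{-1}-K_\sy^{-1})(b_i,w_l)\bigr].
\end{align*}
By Jacobi's identity, $\cM$ is a minor of $K_\sx$ divided by $\pm\det K$.
Laplace expansion writes $\cD$ as a sum of at most $4^k$ products
$\pm\cM_\sx\cM_\sy$. Thus both are polynomials. Let $\|\cdot\|$ be the sum
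of the absolute values of the coefficients, and let $\|\cdot\|_\alpha$ be
this norm divided by $\prod_i\alpha(b_i)\alpha(w_i)$.

Away from the far edges, $\cD$ is discrete holomorphic in every variable.
So is $\cM$, away from the variables of the other color. Both are
antisymmetric in the black variables and in the white variables.

\begin{lemma}\label{lem:apriori}
We have $\|\cM\|_\alpha\le k!\,n^{Ck}$ and
$\|\cD\|_\alpha\le4^kk!\,n^{Ck}$, with $C$ from \textnormal{(H4)}.
\end{lemma}

\begin{proof}
The norm $\|\cM\|$ is at most the normalized partition function with all
$2k$ vertices removed. Superimpose such a matching with a perfect
matching. The alternating path from $b_1$ ends at some $w_l$, and
switching along it is injective and preserves the weight. By induction,
$\|\cM\|$ is at most the permanent of $[\mu(b_i,w_l)]$. Now use (H4).
\end{proof}

\subsection{Currents}

For $2\times2$ matrices $g_e$, let $K_g$ have the blocks $K_eg_e$.
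Kenyon's identity~\cite{Kenyon} states that
\begin{equation}\label{eq:kenyon}
 \frac{\det K_g}{(\det K)^2}
 =\EE\Bigl[\prod_{e\text{ doubled}}\det g_e
   \prod_{\text{loops }\gamma}\tfrac12\tr g(\gamma)\Bigr].
\end{equation}
Here $g(\gamma)$ is the ordered product of $g_e$ for steps from white to
black and of its adjugate for steps from black to white. The identity is
proved for $\mathrm{SL}_2$. The general case follows by absorbing
$\sqrt{\det g_e}$ into the weights and by continuity.

Put $g_e=\diag(\sx_e,\sy_e)$ on far edges. Take curves $I_1,\dots,I_k$
that cross only near edges, and nilpotent matrices $N_i$. We assume that
the $N_i$ are all equal or that the curves lie in disjoint disks. On near
edges put $g_e=1+\sum_it_i\sigma_e(I_i)N_i$, so that $\det g_e=1$. Let $J$
be the coefficient of $t_1\cdots t_k$ in~\eqref{eq:kenyon}. It is a
polynomial in $\sx,\sy$.

We use two cases, both evaluated by Sylvester's determinant identity. If
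every $N_i$ equals
$\sN=\bigl(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\bigr)$, then
\begin{equation}\label{eq:JD}
 J=\sum_{e_1,\dots,e_k}\prod_i\sigma_{e_i}(I_i)K_{e_i}\;
 \cD(b_{e_1},\dots,b_{e_k};w_{e_1},\dots,w_{e_k}).
\end{equation}
If $k$ curves $I_i$ carry
$\bigl(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\bigr)$, $k$ curves
$I_i'$ carry its transpose, and we set $\sy=1$, then
\begin{equation}\label{eq:JM}
 J=(-1)^k\sum_{e,e'}\prod_i\sigma_{e_i}(I_i)K_{e_i}
 \sigma_{e'_i}(I'_i)K_{e'_i}\;
 \cM(b_{e'};w_e)\det\bigl[K^{-1}(b_{e_i},w_{e_l'})\bigr].
\end{equation}

The monomials contributed to~\eqref{eq:kenyon} by one configuration all
record its far multiplicities: the exponents of $\sx_e$ and $\sy_e$ add up
to the multiplicity of $e$.

\begin{lemma}\label{lem:runs}
Let $B_1,\dots,B_k\subset W$ be disjoint disks with
$I_i\subset\frac12B_i$, and let the entries of the $N_i$ have modulus at
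most one. Let $f$ be a linear functional on polynomials. Suppose that on
each monomial $|f|\le\Phi$, where $\Phi$ is a function of the far
multiplicities. Then
\[
 |f(J)|\le2^k\,\EE\Bigl[\Phi\prod_iT(B_i)\Bigr].
\]
In particular $\|J\|\le2^k\EE\prod_iT(B_i)$.
\end{lemma}

\begin{proof}
Fix a configuration. A loop contained in $B_i$ has normalized trace one.
A maximal subarc in $B_i$ of another loop contributes $1+\iota t_iN_i$,
where $\iota$ is its algebraic intersection number with $I_i$. Closing the
subarc along $\partial B_i$ gives a simple closed curve, so $|\iota|\le1$.
At most $T(B_i)$ subarcs meet $I_i$. The coefficient of $t_1\cdots t_k$
selects one subarc for each $i$. The other factors are diagonal with
monomial entries, so each selection gives a polynomial of norm at most
$2^k$.
\end{proof}

\subsection{Marked arches}

Let $r<r'<R'<R$ and $W=\{r'<|z-a|<R'\}$. An \emph{arch} is a maximal run
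of far edges on a loop that also has near edges. It is \emph{inner} or
\emph{outer} according to the side of $W$ on which it lies. It is
\emph{deep} if it reaches $|z-a|\le r$ or $|z-a|\ge R$. The number $M$ of
deep arches is a function of the far multiplicities, and
$M\le T(a;r,r')+T(a;R',R)$.

\begin{lemma}[Counting inequality]\label{lem:marks}
Let $I$ approximate a circle in $W$ centered at $a$. Define $J$ with
$k=2j$ copies of $I$, all carrying $\sN$. For even $j$ and any $M_0$ there
is a linear functional $f$, with $|f|\le M^{2j}\one_{\{M\le M_0\}}$ on
monomials, such that
\[
 \PP\{T(a;r,R)\ge2j,\ M\le M_0\}\le|f(J)|.
\]
If $a\in\RR$, this also holds for odd $j$, with an additional term
$C_jn^{2j}e^{-1/\delta}$ on the right.
\end{lemma}

\begin{proof}
\emph{The functional.}
Choose a base point in each of the two components of the complement of
$W$. Call a point of a component odd if an odd number of loops separate it
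from the base point. This is determined by the far multiplicities. Direct
each arch so that its odd side is on the left. In a monomial, the edges of
an arch $A$ carry $\sx$ and $\sy$ alternately. Put $\varepsilon_A=1$ if
the steps from white to black carry $\sx$, and $\varepsilon_A=-1$
otherwise. A \emph{marking} consists of $j$ inner and $j$ outer deep
arches. Let $f$ be $\one_{\{M\le M_0\}}$ times the sum over all markings
of $\prod_{A\text{ marked}}\varepsilon_A$.

\emph{One marking.}
In~\eqref{eq:kenyon}, the functional replaces an unmarked arch by the
identity and a marked arch by $\pm\mathsf Z$, where
$\mathsf Z=\diag(1,-1)$. The sign is positive if the loop is read in the
direction of the arch. Suppose an even number of loops separate the base
points. Then all arches of a loop are directed consistently, and we read
the loop in that direction. Otherwise all inner arches are reversed, which
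costs the factor $(-1)^j$. For even $j$ this factor is one. For real $a$,
take the base points $a$ and $a+R$. By (H1), no loop separates them, except
with probability $e^{-1/\delta}$.

Put $t=\sum_it_i$. The matrices on near edges telescope, and they
conjugate each outer $\mathsf Z$ by $1\pm t\sN$. The result is quadratic
in $t$, with leading coefficient $-\sN\mathsf Z\sN=-2\sN$. So in the
coefficient of $t^{2j}$ every outer mark becomes $-2\sN$. Now
$\sN\mathsf Z^m\sN$ is $2\sN$ for odd $m$ and zero for even $m$, and
$\tr\sN=0$. Since there are only $j$ inner marks, the coefficient vanishes
unless inner and outer marks alternate on every marked loop. In that case
a loop with $l$ marks of each kind contributes $\frac12(-4)^l$.

\emph{Summation.}
Every alternating marking thus contributes $(-1)^j$ times a number at
least one. If there are $2j$ traversals, an alternating marking exists.
Finally, $J$ is $(2j)!$ times the coefficient of $t^{2j}$.
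\end{proof}

\section{Traversal counts}\label{sec:arms}

\subsection{A first tail bound}

\begin{proposition}\label{prop:first}
There is $C_0$ with the following property. For every sufficiently small
$\epsilon$ and large $n$, each disk $B$ of radius at least
$\rho=n^{-\epsilon}$ satisfies
\[
 \PP\{T(B)\ge k\}\le n^{-k/2},\qquad k\ge\rho^{-C_0}.
\]
\end{proposition}

\begin{proof}
Since $T(B)\le n$, it suffices to prove the bound $n^{-k}$ for multiples
$k$ of four with $\rho^{-C_0}/2\le k\le n$. Let $R$ be the radius of $B$.
Apply Lemma~\ref{lem:marks} with $r=R/2$, $r'=0.6R$, $R'=0.9R$ and
$M_0=n$. By~\eqref{eq:JD}, the probability is at most
$n^{2k}\max\|\cD\|_\alpha$, where all variables lie on edges crossed by
$I$.

Fix an integer $L$. Take $L$ nested annuli around $I$ inside $W$, with
boundaries at least $\rho/(100L)$ apart. Formula~\eqref{eq:cauchy} maps
the values of a discrete holomorphic function on each boundary to its
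values on the next one, and finally to those on $I$. We use supremum norms
weighted by $\alpha$. Each map has norm at most $\rho^{-C}$ for large $n$,
with $C$ independent of $L$ and $\epsilon$. In (H2), replace $b$ in the
denominators by the nearest point of a grid of mesh $\rho^{C'}$, with $C'$
a large constant. This writes each map as an operator of rank
$O(\rho^{-2C'})$ plus one of norm at most $\rho$. Their composition is
therefore $A_1+A_2$, where
\[
 m:=\operatorname{rank}A_1=O(L\rho^{-2C'}),\qquad
 \|A_1\|\le\rho^{-(C+1)L},\qquad\|A_2\|\le\rho^L .
\]
Apply this in all $k$ black variables of $\cD$. By antisymmetry, terms
with more than $m$ factors $A_1$ vanish. Take $C_0=2C'+1$, so that
$(C+2)m\le k/2$ for large $n$. Lemma~\ref{lem:apriori} on the outermost
boundary gives
\[
 \max\|\cD\|_\alpha\le2^k\rho^{Lk-(C+2)Lm}\,4^kk!\,n^{Ck}
 \le\bigl(8\rho^{L/2}n^{C+1}\bigr)^k .
\]
Choose $L$ large in terms of $\epsilon$.
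\end{proof}

In particular, every fixed moment of $T(B)$ is $\preceq1$.

\subsection{Testing against an unconditioned matching}

Lemma~\ref{lem:apriori} loses a large power of $n$, which would swamp the
errors in Lemma~\ref{lem:expansion}. We now reduce the loss to a power of
$\rho$.

\begin{proposition}\label{prop:minors}
Fix $k$. If all variables lie at distance at least $\rho$ inside $W$, then
$\|\cD\|_\alpha\preceq1$.
\end{proposition}

\begin{proof}
Let $X(s)$ be the maximum of $\|\cM\|_\alpha$ over tuples whose points are
at distance at least $s$ from each other and from the complement of $W$.
We show that, for $s$ comparable to $\rho$,
\begin{equation}\label{eq:bootstrap}
 X(s)\preceq1+\delta X(s/3).
\end{equation}
Fix such a tuple. Apply Lemma~\ref{lem:expansion}(i) in the disks of
radius $s/4$ around its points. On the disks of radius $s/5$ we obtain an
expansion $\hat\cM$ of size $\preceq X(s/3)$ and error
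$\preceq\delta X(s/3)$. If some point has $\Im v\le0$, only the error
remains and we are done.

Otherwise choose admissible disks inside these disks, with the points in
their concentric quarters. In~\eqref{eq:JM}, let $I_i$ approximate a
segment in the concentric third of the disk of $w_i$, and let $I_i'$ do
the same for $b_i$. By Lemma~\ref{lem:runs} and
Proposition~\ref{prop:first}, $\|J\|\preceq1$. By (H2), the scalar
determinant in~\eqref{eq:JM} has a Cauchy determinant as its expansion.
Lemmas~\ref{lem:expansion}(ii) and~\ref{lem:derivative} therefore give
\[
 \Bigl\|\hat\cM(z';z)\det\Bigl[\frac1{z_i-z'_l}\Bigr]\Bigr\|
 \preceq1+\delta X(s/3),
\]
where $z'_l=(b_l)_\pm$ and $z_i=(w_i)_\pm$, with any choice of signs.
These $2k$ points are $s$-separated. By Cauchy's product formula, the
determinant has modulus at least $c\rho^C$. Dividing by it and using the
expansion proves~\eqref{eq:bootstrap}.

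Each iteration of~\eqref{eq:bootstrap} gains a factor $\delta^{1/2}$. By
Lemma~\ref{lem:apriori}, a bounded number of iterations gives
$X(s)\preceq1$. The same holds for all smaller values of $k$. Hence
$\|\cD\|_\alpha\preceq1$ on separated tuples. For a general tuple,
apply~\eqref{eq:cauchy} in each variable with its own pair of circles near
$\partial W$, chosen at distance $c\rho$ from the circles of the other
variables.
\end{proof}

\subsection{The estimate for one annulus}

Let $m_p(s)$ be the supremum of $1+\EE\,T(B)^p$ over disks $B\subset\cK$
of radius at least $s$.

\begin{proposition}\label{prop:annulus}
Let $B(a,R)$ be admissible and $\rho\le r<R$. Put $\kappa=j^2$ if
$a\in\RR$. Otherwise assume that $j$ is even and put $\kappa=j^2/2$. There
are $c,C>0$, depending on $j$, such that
\[
 \PP\{T(a;r,R)\ge2j\}\le C(r/R)^\kappa m_{4j}(cr)+C\rho^{-C}\delta .
\]
\end{proposition}

\begin{proof}
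\emph{Reduction to a holomorphic function.}
We may assume $R\ge100r$. Put $k=2j$. Apply Lemma~\ref{lem:marks} with
$r'=2r$, $R'=R/2$ and $M_0=2\rho^{-C_0}$. By
Proposition~\ref{prop:first}, the event $M>M_0$ is negligible. The
functional $f$ has norm $\preceq1$.

Apply Lemma~\ref{lem:expansion}(i) in every variable of $\cD$, with the
same circles of radii $4r$ and $R/4$. By Proposition~\ref{prop:minors},
this gives an expansion $\hat\cD$ of size $\preceq1$ and error
$\preceq\delta$ on $W'=\{5r<|z-a|<R/5\}$. It is antisymmetric in each of
its two groups of variables. Therefore
\[
 F(z_1,\dots,z_k)=f\bigl(\hat\cD(z_1,\dots,z_k;z_1,\dots,z_k)\bigr)
\]
is holomorphic on $(W'^*)^k$ and vanishes to second order on each
diagonal $z_i=z_l$. By~\eqref{eq:JD} and Lemma~\ref{lem:expansion}(ii),
for any approximating curves $I_i$ well inside $W'$,
\begin{equation}\label{eq:fJ}
 \Bigl|f(J)-(2\pi\ii)^{-k}\int_{I_1^*}\cdots\int_{I_k^*}F\Bigr|
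 \preceq\delta .
\end{equation}

\emph{Values near the two boundary circles.}
If $a$ is real, $W'^*$ is one annulus. Otherwise it consists of two annuli
centered at $a$ and $\bar a$. Fix a component for each variable, and let
$\xi_i$ be $z_i$ minus its center. Suppose each $|\xi_i|$ lies in $(6r,7r)$
or in $(R/7,R/6)$, and any two of these radii have a ratio bounded away
from one. Choose disjoint admissible disks, of radii comparable to
$|\xi_i|$, around the points $z_i$ or their reflections. Use~\eqref{eq:fJ}
for segments in these disks. Lemmas~\ref{lem:runs}
and~\ref{lem:derivative} and H\"older's inequality give
\begin{equation}\label{eq:corner}
 \Bigl|F\prod_i\xi_i\Bigr|\le H:=Cm_{4j}(cr)+C\rho^{-C}\delta .
\end{equation}

\emph{Dividing out the zeros.}
Let $V$ be the product of $(\xi_i-\xi_l)^2/(\xi_i\xi_l)$ over the pairs in
the same component. Then $F\prod_i\xi_i/V$ is holomorphic on a product of
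annuli. Consider two tori of the kind used in~\eqref{eq:corner}. On the
first, in a component with $p$ variables, put $\lfloor p/2\rfloor$ of them
near the inner circle and the others near the outer circle. On the second,
exchange inner and outer. On both tori,
\[
 |V|\ge c(R/r)^{\kappa'},\qquad
 \kappa'=\sum_{\text{components}}\lfloor p^2/4\rfloor .
\]
With one component, $\kappa'=j^2$. With two components and even $j$,
$\kappa'\ge j^2/2$.

The logarithm of the maximum modulus on a torus is convex in the
logarithms of the radii. On the torus of geometric mean radii, all
$|\xi_i|$ are comparable to $\sqrt{rR}$ and $|V|\le C$. So
$|F\prod_i\xi_i|\le C(r/R)^\kappa H$ there. When all $I_i$ equal the closed
curve $I$, the integral in~\eqref{eq:fJ} can be evaluated on such tori.
Lemma~\ref{lem:marks} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(i)}

By Proposition~\ref{prop:annulus}, it suffices to show that for each $p$
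there is $\epsilon>0$ for which $m_p(n^{-\epsilon})$ is bounded. We may
take $p=4j$ with $j$ large and even.

Let $B$ have radius $s$, and let $h$ be small. Cover the concentric circle
of radius $3s/4$ by at most $7/h$ disks $B(z,hs)$. If
$\Im z\ge\sqrt h\,s$, attach to $z$ the annulus with center $z$ and radii
$hs$, $\sqrt h\,s$. If $|\Im z|<\sqrt h\,s$, attach the annulus with
center $\Re z$ and radii $2\sqrt h\,s$, $s/8$. By (H1), the remaining
disks can be ignored. Every traversal counted by $T(B)$ contains a
traversal of one of these annuli. Hence
\[
 \PP\{T(B)\ge14j/h\}\le Ch^{j^2/4-1}m_p(chs)+h^{-1}\theta,
\]
where $\theta$ is the error term of Proposition~\ref{prop:annulus}. We
apply that proposition at the scale $\rho_1=\rho^{C_0+3}$.

For $s\ge\rho$, Proposition~\ref{prop:first} controls the tail beyond
$\rho^{-C_0}$. Summing over dyadic $h$ between $c\rho^{C_0}$ and a small
$h_0$ gives
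\begin{equation}\label{eq:recursion}
 m_p(s)\le Ch_0^{-p}+C\sum_hh^{j^2/4-1-p}m_p(chs),
\end{equation}
provided $\epsilon$ is small enough to absorb the errors. Put
\[
 A=2C_0(C_0+3)p,\qquad
 Y=\sup_{\rho_1\le s\le\sqrt\rho}(s/\sqrt\rho)^Am_p(s).
\]
For $s\le\rho$ the quantity in the supremum is bounded, because
$m_p(\rho_1)\le C\rho_1^{-C_0p}$. Thus~\eqref{eq:recursion} gives
\[
 Y\le Ch_0^{-p}+CY\sum_{h\le h_0}h^{j^2/4-1-p-A}.
\]
Since $p+A$ is linear in $j$, the exponent is positive for large $j$.
Choose $h_0$ so that the coefficient of $Y$ is at most $1/2$. Then
$m_p(\sqrt\rho)\le Y\le C$. \qed

\section{From finite punctures to curves}\label{sec:curves}

\subsection{The finite-puncture law}\label{subsec:punctures}

Fix distinct points $z_1,\dots,z_m\in\HH$ and disjoint cuts $\gamma_i$
from $z_i$ to distinct real points. The \emph{reduced lamination} of a
loop collection is the multiset of homotopy classes of its loops that
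surround at least two punctures. Given nilpotent $2\times2$ matrices
$A_i$, assign $1+A_i$ to a crossing of $\gamma_i$ from left to right and
$1-A_i$ to the reverse crossing. The \emph{correlator} is the expected
product, over all loops, of half the trace of the ordered product of these
matrices. Let $\mathcal O$ be the operator on
$\bigoplus_iL^2(\gamma_i^*;\mathbb C^2)$ given by
\[
 (\mathcal Ou)_i(z)=\sum_{l\ne i}\int_{\gamma_l^*}
 \frac{A_lu_l(z')\,dz'}{2\pi\ii(z-z')}.
\]
We use the following known result.

\begin{theorem}\label{thm:known}
The correlator of $\CLE_4$ is $\det_2(1+\mathcal O)$. If finitely
supported laws on reduced laminations have correlators converging to it
locally uniformly in $(A_i)$, then these laws converge in total variation
to the law of the reduced lamination of $\CLE_4$.
\end{theorem}

The first statement is \cite[Lemma~9.11]{Li}, in its half-plane form, and
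rests on~\cite{Dubedat,BW}. By Cauchy's theorem the determinant is
unchanged by isotopies of the cuts. The second statement follows from the
coefficient estimate \cite[Theorem~1.4]{BC} and the tail bound
\cite[Corollary~1.5]{BW}; see \cite[Theorem~9.12]{Li}.

Choose the cuts polygonal, with endpoints inside a compact interval
$\mathcal R\subset U\cap\RR$. By (H1), with probability tending to one no
loop meets $\mathcal R$. Laminations in the complement of $\mathcal R$ on
the sphere are naturally identified with those in $\HH$.

\begin{lemma}\label{lem:laminations}
The reduced lamination of the double-dimer loops converges in total
variation to that of $\CLE_4$.
\end{lemma}

\begin{proof}
Replace the cuts by approximating curves $I_i$, with a small fixed $\rho$.
Apply~\eqref{eq:kenyon} with $g_e=1+\sum_i\sigma_e(I_i)A_i$ on all edges,
and let $X$ be its integrand. Then $\EE X=\det(1+B)$, where
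$B_{ee'}=K^{-1}(b_e,w_{e'})\sigma_{e'}K_{e'}A_l$ for $e'$ crossed by
$I_l$. As in \cite[Proposition~7.1]{Li}, write $B=O+\Delta$, where
$\Delta$ consists of the blocks with both edges on the same curve. Since
$A_l^2=0$, we have $\Delta^2=O\Delta=0$. Hence
$\EE X=\det(1+O)=\det_2(1+O)$.

After a diagonal similarity, (H2) bounds $O_{ee'}$ by
$C(|\sigma_e|\ell_e|\sigma_{e'}|\ell_{e'})^{1/2}$. So the Hilbert--Schmidt
norms are bounded. By Lemma~\ref{lem:expansion}(ii),
$\tr O^k\to\tr\mathcal O^k$ for each $k\ge2$. The entire functions
$t\mapsto\det_2(1+tO)$ are therefore locally bounded and have convergent
Taylor coefficients. This gives $\EE X\to\det_2(1+\mathcal O)$, locally
uniformly in $(A_i)$.

It remains to condition on the event in (H1), on which $X$ is the
observable of the lamination. Surround the curves by disjoint Jordan
domains. As in Lemma~\ref{lem:runs}, each maximal subarc in one of them
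contributes $1+\iota A_i$ with $|\iota|\le1$. Hence
$|X|\le C^{\sum_BT(B)}$, where $B$ runs over a fixed finite family of
disks. Apply Proposition~\ref{prop:first} with
$\rho^{-C_0}\le\delta^{-1/2}$. The exceptional event contributes at most
$C^{\delta^{-1/2}}e^{-1/\delta}+o(1)=o(1)$ to $\EE|X|$. Now apply
Theorem~\ref{thm:known}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}(ii)}

The loops of $\CLE_4$ are simple and disjoint, and they avoid the
boundary~\cite{SW}. In the disk, only finitely many exceed any given
diameter \cite[Lemma~2.1]{APP}. Choose a rectangle
$\cK_1\subset\HH$ containing $\cK$ such that, with probability at least
$1-\varepsilon/2$, it contains every $\CLE_4$ loop that meets a fixed
neighborhood of $\cK$. Choose two more closed rectangles
$\cK_2,\cK_3\subset\HH$, each containing the previous one in its interior.

\emph{The grid.}
Tile $\cK_3$ by squares of side $\eta$, with $\eta$ small compared with
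$\varepsilon$ and with all the margins. Divide the sides of the squares
into intervals of length $h$, and puncture at their endpoints. After a
generic translation, the punctures avoid all the graphs. Call a collection
\emph{good} if $T(a;h,\eta)\le3$ for the midpoint $a$ of every interval.

There are $O(1/h)$ intervals. By part~(i) with $j=2$, the discrete
collection is good with probability $1-O(h)$ for large $n$. The collection
$\CLE_4$ is almost surely good for small $h$. Otherwise, by compactness,
two different loops would meet or some loop would have a double point. By
Lemma~\ref{lem:laminations}, we can fix $h$ and couple the collections so
that, with probability at least $1-\varepsilon/2$, both are good and have
the same reduced lamination.

\emph{Backtracking arcs are short.}
Regard the exterior of $\cK_3$ on the sphere as one more cell. The
punctured sphere retracts onto the dual graph, which has a vertex in each
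cell and an edge through each interval. Choose the retraction so that each
cell goes to the star of its vertex and each interval is the preimage of
the midpoint of its edge. Lift paths to the universal covering tree.

We claim that, in a good collection, a subarc with a closed lift that
meets $\cK_2$ has diameter at most $C\eta$. Let $z$ be its initial point.
Its final point lies in the same closed cell. If the claim fails, the
subarc contains a point $z'$ with $|z-z'|>30\eta$ such that $z$ or $z'$ is
within $30\eta$ of $\cK_2$. The geodesic between the lifts of $z$ and $z'$
passes through the midpoint of an edge whose interval is more than $2\eta$
from the cells of both points. The parts of the subarc before and after
$z'$ must both meet that interval. This gives four traversals, a
contradiction.

\emph{Comparison with the reduced walk.}
If a loop $\gamma$ is contractible on the punctured sphere and meets
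$\cK$, the claim shows that its diameter is at most $C\eta$. Otherwise its
periodic lift runs along an axis of the tree, which projects to a reduced
closed walk $\gamma^{\rm red}$. Let $\vartheta(t)$ be the running maximum
of the projection of the lift onto the axis. For every $t$ there are
$t_1\le t\le t_2\le t_1+1$ such that the lift is at the axis point
$\vartheta(t)$ at both times $t_1$ and $t_2$. By the claim,
\[
 |\gamma(t)-\gamma^{\rm red}(\vartheta(t))|\le C\eta
\]
whenever one of these two points lies in $\cK_2$ at distance at least
$3\eta$ from its boundary. In particular, a loop that meets $\cK$ and
surrounds only one puncture has diameter at most $C\eta$.

All other loops meeting $\cK$ belong to the common reduced lamination.
Pair the loops of that lamination by homotopy class. If one loop of a pair
meets $\cK$, the common reduced walk comes within $C\eta$ of $\cK$, and so
does the $\CLE_4$ loop. That loop then lies in $\cK_1$, so the walk stays
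within $C\eta$ of $\cK_1$. The displayed bound now applies to both loops
at all times. Since $\vartheta$ is a uniform limit of homeomorphisms, the
two loops are at distance at most $C\eta$. We keep only these pairs. \qed

\section{The inverse Kasteleyn matrix of the diamond}\label{sec:diamond}

We verify Definition~\ref{def:cauchy} for arbitrary parameters. Constants
are uniform in the parameters on each compact set considered. Lengths of
unbounded contours are spherical; all the forms that we integrate are
regular at $\infty$.

\subsection{An exact inverse}

For the edge in the square $[i-1,i]\times[j-1,j]$, put
$K_e=(-1)^{i+j+1}(p_i-q_j)$. Each face has exactly one negative entry, so
this is a Kasteleyn matrix. Suppose a step from a face $f$ to a face $f'$
crosses $e=wb$ with $w$ on its left. Then~\eqref{eq:E} gives
\begin{equation}\label{eq:telescope}
 K_e\,(z-z')\frac{E_b(z)}{E_w(z')}
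 =\frac{E_{f'}(z)}{E_{f'}(z')}-\frac{E_f(z)}{E_f(z')}.
\end{equation}
Let $C_b$ be a cycle with index one about the odd-indexed $q$'s and zero
about the even-indexed ones. Let $C_w$ be a cycle whose index $\chi$ is
one at the even-indexed $p$'s and zero at the odd-indexed ones. On the
sphere, indices are normalized by these conditions. Write $u_b,u_w$ for
the first coordinates of $b,w$.

\begin{lemma}[{\cite{BT}}]\label{lem:inverse}
We have
\begin{equation}\label{eq:inverse}
 K^{-1}(b,w)=\frac1{(2\pi\ii)^2}\int_{C_b}\int_{C_w}
 \frac{E_b(z)}{E_w(z')}\frac{dz'\,dz}{z-z'}
 +\frac1{2\pi\ii}\int_{C_b}(\chi-\one_{\{u_b>u_w\}})\frac{E_b}{E_w}\,dz .
\end{equation}
\end{lemma}

\begin{proof}
We check the formula in our conventions. Let $\Xi$ be the sum of the
principal parts of $1/E_w$ at the even-indexed $p$'s. The right side is
\[
 \frac1{2\pi\ii}\int_{C_b}E_b\bigl(\Xi-\one_{\{u_b>u_w\}}/E_w\bigr)\,dz .
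\]
The integrand is $O(z^{-2})$ and has poles only at the $q$'s. Add
parameters $q_0\in Q_2$ and $q_{2N+1}\in Q_1$, and extend the formula to
black vertices with $v=-1$ or $v=2N+1$. It vanishes there, because all
poles then lie in one family. Summing~\eqref{eq:telescope} around a white
vertex $w'=(u,v)$ gives $\sum_bK(w',b)E_b=0$. So applying $K$ at $w'$
gives zero unless $u=u_w$. In that case it gives
\[
 \frac1{2\pi\ii}\int_{C_b}\frac{E_{w'}}{E_w}
 \Bigl(\frac1{z-q_{v+1}}-\frac1{z-q_v}\Bigr)dz .
\]
This is one if $w'=w$. Otherwise all poles lie in one family and it is
zero.
\end{proof}

\subsection{Critical points}

The function $S_x'$ is a finite sum $\sum_cm_c/(z-c)$ over real atoms with
total mass zero. Suppose there are $\nu$ atoms and the signs of the masses
change $\kappa$ times around $\RR\cup\{\infty\}$. The form $dS_x$ has
$\nu-2$ zeros, and an odd number of them lie between any two consecutive
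atoms of the same sign. This accounts for all but $\kappa-2$ zeros. For
$x$ in the open square, $\kappa=4$. For $x$ on its boundary, and for every
difference $S_x-S_{x'}$ with $x\ne x'$, we have $\kappa=2$. In the latter
cases all zeros are real, with at most one between consecutive atoms.

\begin{lemma}\label{lem:psi}
For each $\zeta\in\HH$ there is exactly one $x=\Psi_N(\zeta)$ with
$S_x'(\zeta)=0$. The map $\Psi_N$ is a homeomorphism onto an open subset
of $(0,1)^2$.
\end{lemma}

\begin{proof}
The points $1/(\zeta-t)$, $t\in\RR\cup\{\infty\}$, form a circle, on which
the four intervals give four arcs. Write $S_x'(\zeta)=a(s)-a'(y)$. The
path $a$ runs from the convex hull of the arc $P_2$ to that of $P_1$,
inside the convex hull of their union. The path $a'$ does the same for
$Q_2$ and $Q_1$. The arcs alternate, so the paths meet. The count of zeros
shows that $x$ is unique, that it lies in the open square, and that
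$\Psi_N$ is injective. Continuity follows from uniqueness and compactness,
and openness from invariance of domain.
\end{proof}

Let $\Sigma$ be the union of the four intervals. In the setting of
Theorem~\ref{thm:main}(ii), let $\Sigma$ instead be the finite set of
values. Pass to a subsequence along which $S_x'$ converges, uniformly in
$x$ and locally uniformly off $\Sigma$.

Write a pair of zeros of $S'_x$ as $t\pm\sqrt\xi$, so that
$\xi=-(\Im\zeta)^2$ in the liquid region. Let $\Theta_x(t,\xi)\in\RR^2$ be
the remainder of $S_x'$ modulo $(z-t)^2-\xi$. The functions
$(S_x'-S_{x'}')/|x-x'|$ form a normal family off $\Sigma$. Their limits
are nonzero and, by Hurwitz's theorem, have no nonreal or multiple zeros
there. Consequently
\begin{equation}\label{eq:transversal}
 |\Theta_x(t,\xi)-\Theta_{x'}(t,\xi)|\asymp|x-x'|,
\end{equation}
locally uniformly near the points with $\xi<0$, and near those with
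$\xi=0$ and $t\notin\Sigma$.

Let $\Im\zeta\to0$. For each real $t\notin\Sigma$ we obtain a unique
$x(t)$ for which the limiting $S'_{x(t)}$ has a multiple zero at $t$. This
point lies in the open square, again by Hurwitz's theorem. Call $t$
\emph{regular} if the zero is exactly double. Regular points are open and
dense in $\RR\setminus\Sigma$. Indeed, if no point of an interval were
regular,~\eqref{eq:transversal} would give
$|x(t)-x(t')|=O(|t-t'|^2)$ there. Then $x(t)$ would be constant and
$S'_{x(t)}$ would vanish identically.

Fix a regular point $t_0$. For $x$ near $x(t_0)$ and large $N$, the
function $S_x'$ has exactly two zeros $t\pm\sqrt\xi$ near $t_0$. By the
Weierstrass preparation theorem and~\eqref{eq:transversal},
$x\mapsto(t,\xi)$ is a uniformly bi-Lipschitz chart. Its image contains a
fixed rectangle around $(t_0,0)$. For the same reason, $\Psi_N$ is
uniformly bi-Lipschitz on compact subsets of $\HH$.

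\subsection{The drawing}

Let $n=4N^2$ and $\delta=n^{-c}$, with $c$ sufficiently small, and put
$\eta=\delta^3$ and $\xi_0=N^{-1/2}$. We redraw $G_N$ as follows. On the
part of the liquid region with $\Im\zeta\ge\eta$ and $|\zeta|\le N$, use
the coordinate $\zeta$. Fix a small open interval $\mathcal J$ around
$t_0$. Send a point with $t\in\mathcal J$ and $-\eta^2\le\xi\le2\xi_0$ to
$t+\ii g(\xi)$, where $g$ is piecewise linear with
\[
 g(-\eta^2)=\eta,\qquad g(\xi_0)=0,\qquad g(2\xi_0)=-1.
\]
Extend this map to a homeomorphism of the sphere by the Schoenflies
theorem. Put $U=\HH\cup(\mathcal J+\ii(-1,0])$. Thus a thin frozen layer
is spread out below the real axis.

\begin{proposition}\label{prop:verify}
In this drawing, $G_N$ has Cauchy type in $U$.
\end{proposition}

The proof occupies the rest of the section. Fix a compact $\cK\subset U$.
A vertex $v$ is a \emph{bulk vertex} if $\xi\le-\eta^2$, and an
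\emph{edge vertex} otherwise. Put $\zeta_v=t+\ii\sqrt{\max(-\xi,0)}$. Let
$h_1,h_2$ be the values of $\Re S_x$ at $t\pm\sqrt\xi$, where $x$ is the
position of $v$ in the square. Define
\[
 \cA=\frac{h_1+h_2}2,\qquad D=N|h_1-h_2|,\qquad
 \omega(v)=\frac{e^{\pm N\cA-D/2}}{(N^{2/3}+N|\xi|^{1/2})^{1/2}},
\]
with the plus sign for black vertices. We have $D=0$ for $\xi\le0$. For
$\xi>0$, $D$ is $N\xi^{3/2}$ times a positive Lipschitz function. Both
$N\cA$ and $D$ change by $O(1)$ along an edge.

\subsection{Localization}

\begin{lemma}\label{lem:local}
Let $b,w\in\cK$ and $\rho\ge\sqrt\delta$, and suppose
$|\zeta_b-\zeta_w|\ge c\rho$. For suitable contours, $K^{-1}(b,w)$ equals
the double integral in~\eqref{eq:inverse}, restricted to $z$ within
$c\rho/10$ of $\zeta_b$ or $\bar\zeta_b$ and $z'$ within $c\rho/10$ of
$\zeta_w$ or $\bar\zeta_w$. The error is at most
$e^{-c'N\rho^3}\omega(b)\omega(w)$.
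\end{lemma}

\begin{proof}
\emph{Gradient lines.}
Take a face $f$ with even coordinates and critical point $\zeta$, where
$\Im\zeta\ge\eta/2$. Four gradient lines of $\log|E_f|$ leave $\zeta$,
alternately descending and ascending. They end on the real line, at an
atom or a critical point. Every real critical point is simple and lies
between two atoms of the same sign. Between two poles it is a maximum in
the vertical direction, and between two zeros it is a minimum. So
descending lines end in $P_1\cup P_2$ and ascending lines in
$Q_1\cup Q_2$. Since the lines are disjoint and alternate, they end in
four different intervals.

Along any circle the derivative of $\arg E_f$ is rational of degree
$O(N)$. By Crofton's formula, the lines have length $O(N)$. Near $\zeta$
in $\HH$ we have $|S'(z)|\ge c|z-\zeta|^2$. Hence on the descending lines
\begin{equation}\label{eq:drop}
 |E_f(z)|\le C|E_f(\zeta)|e^{-cN\min(1,|z-\zeta|)^3},
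\end{equation}
and $1/E_f$ satisfies the same bound on the ascending lines.

\emph{Keeping away from the parameters.}
Push the descending lines out of the $N^{-2}$-neighborhood of
$Q_1\cup Q_2$. Stop each of them when it comes within $N^{-2}$ of
$P_1\cup P_2$, and join it to the nearest point of that set. These moves
increase the distances to the nearby poles or decrease the distances to
the nearby zeros, so they preserve~\eqref{eq:drop}. By~\eqref{eq:drop} the
final segments cannot meet the ascending lines. The two ends therefore
remain in different intervals. Treat the ascending lines symmetrically.

Let $C_b$ be the descending path of a face next to $b$, minus its
reflection. Let $C_w$ be obtained in the same way from the ascending path
of a face next to $w$. For an edge vertex, use instead a face with nearly
the same $t$ and with $\xi$ close to $-\eta^2$. It is $O(N\eta^2)$ steps
away, and each step changes the bounds by at most a factor $N^C$. The
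total loss $e^{CN\eta^2\log N}$ is negligible, since
$\rho^3\ge\eta^{1/2}$.

Finally, move the paths by $O(N^{-10})$ so that, off their final segments,
they lie on two interlaced square grids. They then cross at most $N^C$
times, and $\iint|dz||dz'|/|z-z'|\le N^C$. By~\eqref{eq:drop}, the part of
the double integral outside the stated disks is negligible.

\emph{The single integral.}
The function $E_b/E_w$ has zeros in one $P$-interval and one $Q$-interval,
and poles in the other two. Let $\Gamma$ be the real arc that contains the
first two intervals and avoids the others. The factor
$\chi-\one_{\{u_b>u_w\}}$ vanishes where $C_b$ meets the $P$-interval
containing poles. So the single integral is a sum of terms
\[
 \pm\frac1\pi\Im\int^{z_*}\frac{E_b}{E_w}\,dz,
\]
one for each crossing point $z_*\in\HH$. The integral runs through $\HH$
from any point of $\Gamma$. Each $z_*$ is far from at least one of
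$\zeta_b,\zeta_w$, so $|E_b/E_w|$ is negligible there by~\eqref{eq:drop}.
Multiply $E_b/E_w$ by two linear factors that cancel one pole from each
interval. The product has degree zero and two sign changes. As above, its
descending line from $z_*$ has length $O(N)$, ends in $\Gamma$, and can be
pushed away from the poles. Integrating along this line shows that each
term is negligible.
\end{proof}

\subsection{Local integrals}

Near $\zeta_v$ we have $E_v=e^{NS_x}R_v$, where $R_v$ and $1/R_v$ are
holomorphic and bounded. For bulk vertices define
\[
 \phi(b)=\frac{E_b(\zeta_b)}{2\pi\ii}\sqrt{\frac{2\pi}{-NS''_x(\zeta_b)}},
 \qquad
 \phi(w)=\frac1{2\pi\ii\,E_w(\zeta_w)}\sqrt{\frac{2\pi}{NS''_x(\zeta_w)}},
\]
where the roots point along the contours. Then $|\phi|\asymp\omega$. Let
$\psi$ be holomorphic and bounded by one on the local disks. Laplace's
method gives
\begin{equation}\label{eq:laplace}
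 \frac1{2\pi\ii}\int_{\rm local}E_b\psi\,dz
 =\phi(b)\psi(\zeta_b)+\bar\phi(b)\psi(\bar\zeta_b)
 +O\bigl(N^{-1/2}\eta^{-C}\omega(b)\bigr).
\end{equation}

For edge vertices we use the normal form of Chester, Friedman and
Ursell~\cite{CFU}. On a fixed disk about $t_0$ there is a real conformal
coordinate $\tau$, with uniform bounds, in which
$S_x=\cA+\tau^3/3-\xi'\tau$ up to an imaginary constant, where
$\xi'\asymp\xi$. One branch of the descending line enters the valley
along the real axis and cancels against its reflection. What remains of
$C_b$ is the Airy contour. Deforming it through the saddles gives
\begin{equation}\label{eq:airy}
 \Bigl|\int_{\rm local}E_b\psi\,dz\Bigr|\le C\omega(b).
\end{equation}
Both estimates hold for white vertices with $1/E_w$ in place of $E_b$.

Put $\pi_e=\min\{\PP(e),1-\PP(e)\}$, where $\PP(e)=K_eK^{-1}(b_e,w_e)$ is
the probability that a matching contains $e$. We claim that
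\begin{equation}\label{eq:frozen}
 \pi_e\le N^Ce^{-D}.
\end{equation}
We may assume $D\ge C\log N$. After the deformation just described,
carried out in the fixed disk, $|e^{NS_x}|$ is at most $N^Ce^{N\cA-D/2}$
on $C_b$ and at least $N^{-C}e^{N\cA+D/2}$ on $C_w$. The cycles are thus
at distance at least $N^{-C}$, and the double integral
in~\eqref{eq:inverse} is at most $N^Ce^{-D}$. For an edge with parameters
$p,q$ we have $E_b/E_w=1/((z-p)(z-q))$ and $|K_e|=|p-q|$. Since $\chi$ is
constant on each component of $C_b$, the single integral contributes an
integer to $\PP(e)$. This proves~\eqref{eq:frozen}.

\subsection{Monomers}

The next inequality is an instance of the usual switching of paths.

\begin{lemma}\label{lem:switch}
Let $l\ge2$, and let $e_i=w_ib_i$, $i\in\mathbb Z/l\mathbb Z$, be
vertex-disjoint edges. Then
\[
 \prod_i|K_{e_i}|\,\mu(b_i,w_{i+1})\le l\,\pi_{e_1}.
\]
\end{lemma}

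\begin{proof}
Superimpose matchings that miss $\{b_1,w_2\}$ and $\{b_l,w_1\}$. The
alternating path from $b_1$ ends at $w_2$ or at $b_l$. Switch along it and
add $e_1$ to the matching that now misses both its ends. We obtain a
perfect matching and a matching that misses $\{b_l,w_2\}$. The operation
is injective, because the location of $e_1$ shows which case occurred.
Repeating it produces $l$ perfect matchings and preserves the total
weight. The edge $e_1$ was absent from two of the original matchings and
was added once. So it belongs to at least one of the final matchings but
not to all. For independent matchings, this event has probability at most
$l\pi_{e_1}$.
\end{proof}

\begin{lemma}\label{lem:monomer}
For $b,w\in\cK$,
\[
 \mu(b,w)\le n^C\exp\bigl(N\cA(b)-N\cA(w)-\tfrac12|D(b)-D(w)|\bigr).
\]
\end{lemma}

\begin{proof}
\emph{A lower bound.}
Fix a black vertex $b^*$ at a position $\zeta_0\in\HH$ a fixed distance
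from $\cK$. We claim that each $b\in\cK$ has
\begin{equation}\label{eq:lower}
 |K^{-1}(b,w_0)|\ge n^{-C}\omega(b)\omega(w_0)
\end{equation}
for some neighbor $w_0$ of $b^*$. By Lemma~\ref{lem:local} and Laplace's
method in the white variable,
\[
 K^{-1}(b,w_0)=2\Re[\phi(w_0)\Upsilon]+O(N^{-1/2})\omega(b)\omega(w_0),
 \qquad
 \Upsilon=\frac1{2\pi\ii}\int_{\rm local}\frac{E_b(z)\,dz}{z-\zeta_0}.
\]
For two suitable neighbors, the ratio of the numbers $\phi(w_0)$ is close
to $(\zeta_0-p')/(\zeta_0-p)$ with $p\in P_1$, $p'\in P_2$, which is not
real. So it suffices to show that $|\Upsilon|\ge cN^{-1/3}\omega(b)$.

In the bulk,~\eqref{eq:laplace} gives $|\Upsilon|\ge c\eta\,\omega(b)$,
since $\zeta_b$ is closer to $\zeta_0$ than $\bar\zeta_b$ is. For an edge
vertex, expand the amplitude to first order in $\tau$. With
$X=N^{2/3}\xi'$,
\[
 \Upsilon=e^{N\cA}\bigl(c_0N^{-1/3}\Ai(X)+c_1N^{-2/3}\Ai'(X)\bigr)
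 +O(N^{-2/3}+|\xi|)\,\omega(b).
\]
Here $|c_0|$, $|c_1|$ and $|\Im(c_1/c_0)|$ are all comparable to one,
because $1/(z-\zeta_0)$ is the only nonreal factor of the amplitude. The
functions $\Ai$ and $\Ai'$ are real and have no common zero. With their
classical asymptotics this gives
$|\Upsilon|\ge c(N^{-1/3}+|\xi|^{1/2})\omega(b)$, proving~\eqref{eq:lower}.

The same statement holds with the colors exchanged. Choose a white vertex
$w^*$ at a fixed distance from $\cK$ and from $b^*$, such that the pair
$(b^*,w^*)$ also satisfies the bound in~\eqref{eq:lower}. This is possible
by the argument just given.

\emph{Switching.}
Take disjoint edges $e=w'b$ and $e'=wb'$. Choose a neighbor $w_0$ of $b^*$
for $b'$, and a neighbor $b_0$ of $w^*$ for $w'$, as in~\eqref{eq:lower}.
Apply Lemma~\ref{lem:switch} to $e$, $e'$, $w_0b^*$ and $w^*b_0$. Since
$\mu\ge|K^{-1}|$,
\[
 \mu(b,w)\le n^C\frac{\min(\pi_e,\pi_{e'})}{\omega(b')\omega(w')}.
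\]
Now use~\eqref{eq:frozen} and the definition of $\omega$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:verify}}

For bulk vertices keep $\phi$ and put $\alpha=C\omega$. For edge vertices
put
\[
 \phi=0,\qquad\alpha=\delta^{-1}\omega+n^{-10}e^{\pm N\cA}.
\]
Condition (H4) follows from Lemma~\ref{lem:monomer}. Edges in $\cK$ have
diameter $O(N^{-1/2})$. On $\cK_-$ we have $D\ge cN^{1/4}$, so (H1)
follows from~\eqref{eq:frozen} and the definition of $\alpha$.

\emph{Condition \textnormal{(H2)}.}
Suppose first that $|\zeta_b-\zeta_w|\ge c\rho$, with $c$ small. Combine
Lemma~\ref{lem:local} with~\eqref{eq:laplace} and~\eqref{eq:airy}. If an
edge vertex is involved, the whole entry is
$O(\rho^{-1})\omega(b)\omega(w)$, and the factor $\delta^{-1}$ in $\alpha$
makes it an admissible error. If $|\zeta_b-\zeta_w|<c\rho$ while the drawn
positions are $\rho$ apart, the separation is vertical and one vertex lies
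below $\RR$. Then $|D(b)-D(w)|\ge c'\rho N^{1/4}$, and
Lemma~\ref{lem:monomer} makes $K^{-1}(b,w)$ negligible.

\emph{Condition \textnormal{(H3)}.}
From each endpoint below height $\rho/4$, go up to that height along
$t=\mathrm{const}$. Join the resulting points by a segment. Approximate
this curve by a dual path with $O(N)$ steps. In the bulk,
$\ell_e\le C/(N|\xi|^{1/2})$. On the vertical parts, $O(N\Delta+1)$ steps
have $\xi$ in a given interval of length $\Delta$. Thus the total of
$\ell_e$ is $O(1/\rho)$, and the edge vertices contribute only
$O(\delta^{-2}\eta)=O(\delta)$. The height changes by $O(\eta)$ along
their part of the path.

For a bulk face $f$, let $\zeta_f$ be the nearby critical point of $E_f$.
Consider a step from $f$ to $f'$. Letting $z'\to z$
in~\eqref{eq:telescope} gives
\[
 \sigma_eK_eE_b/E_w=\pm\bigl((\log E_{f'})'-(\log E_f)'\bigr).
\]
At $\zeta_f$ the bracket is $-NS''(\zeta_{f'}-\zeta_f)+O(N^{-1}\eta^{-C})$.
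Hence
\[
 \sigma_eK_e\phi(w)\phi(b)
 =\pm\frac{\zeta_{f'}-\zeta_f}{2\pi\ii}+O(N^{-2}\eta^{-C}).
\]
The sign is the same everywhere, because the two contours always cross in
the same direction. Next take $z=\zeta_f$ and $z'=\bar\zeta_f$
in~\eqref{eq:telescope}. Up to the same error,
$\sigma_eK_e\bar\phi(w)\phi(b)$ is a fixed multiple of the increment from
$f$ to $f'$ of
\[
 \frac1{N|S''(\zeta_f)|\,\Im\zeta_f}\,
 \frac{E_f(\zeta_f)}{E_f(\bar\zeta_f)},
\]
which is $O(N^{-1}\eta^{-C})$. Both sums therefore telescope, which proves
(H3) up to the sign. If the sign were negative,~\eqref{eq:cauchy} and the
proof of Lemma~\ref{lem:expansion}(ii), applied to $K^{-1}(\cdot,w)$ in a
bulk disk, would show that its main term in (H2) equals its own negative.
This contradicts~\eqref{eq:lower}. \qed

\section{Proof of the main theorem}\label{sec:global}

\subsection{Arbitrary parameters}

If Theorem~\ref{thm:main}(i) failed, it would fail along some sequence of
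parameter arrays. Pass to a subsequence as in Section~\ref{sec:diamond}
and choose a regular point outside the four intervals.
Proposition~\ref{prop:verify} and Theorem~\ref{thm:general}(ii) match the
loops in the coordinate $\zeta$ with arbitrary accuracy. With high
probability, the paired loops lie in a fixed compact subset of $\HH$, on
which the maps $\Psi_N$ are uniformly Lipschitz. Applying $\Psi_N$ gives
a contradiction. \qed

\subsection{Frozen regions}

Assume now the hypotheses of Theorem~\ref{thm:main}(ii). In this section
$S_x$ denotes the limiting function. It is affine in $x$, and its atoms
lie in the finite set $\Sigma$. Put
$\Pi_x(z)=S_x'(z)\prod_{c\in\Sigma}(z-c)$, regarded as a binary form of
degree $|\Sigma|-2$.

By the count of zeros, $\Pi_x-\Pi_{x'}$ has only simple real roots when
$x\ne x'$. So divisibility of $\Pi_x$ by $(z-\zeta)(z-\bar\zeta)$ is a
nonsingular linear system for $x$. Its solution $\Psi(\zeta)$ is
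continuous on the closed half-plane, including $\infty$, and it is the
limit of $\Psi_N$ on $\HH$.

The map $\Psi$ is injective. For $x$ in the open square, each such divisor
uses up the two zeros not accounted for by the count. For $x$ on the
boundary of the square, $dS_x$ has only simple real zeros, and at most one
of them can coincide with a value of zero mass. Thus $L=\Psi(\HH)$ is a
Jordan domain.

\begin{lemma}\label{lem:outside}
For each $\eta>0$, with probability tending to one every loop of
$\mathcal L_N$ lies within distance $\eta$ of $L$.
\end{lemma}

\begin{proof}
Fix $x\in[0,1]^2$ outside the closure of $L$ and put $h=\Re S_x$. Let
$\lambda$ be the highest level at which $\{h\ge\lambda\}$ joins a value in
$Q_1$ to one in $Q_2$. Let $\Lambda$ be the lowest level at which
$\{h\le\Lambda\}$ joins a value in $P_1$ to one in $P_2$. We claim that
$\lambda<\Lambda$.

Otherwise both connections exist at a common level $l$. Reflect the two
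paths into the closed upper half-plane, and choose them to touch
$\{h=l\}$ at finitely many points. Their endpoints alternate, so they must
meet. The first path can be moved off a point of the level set unless that
point is an endpoint or $\{h>l\}$ is locally disconnected there in the
half-plane. The same holds for the second path and $\{h<l\}$. Hence there
is a meeting point $\zeta$ of one of three kinds: a nonreal critical
point, a multiple real critical point, or a value of zero mass that is a
critical point. In each case $(z-\zeta)(z-\bar\zeta)$ divides $\Pi_x$, so
$x=\Psi(\zeta)$. This is a contradiction.

Choose generic levels $\lambda<\lambda'<\Lambda'<\Lambda$. Let $C_b$ be
the boundary of the components of $\{h>\lambda'\}$ that contain values in
$Q_1$, together with small circles around the other values in $Q_1$.
Construct $C_w$ in the same way from $\{h<\Lambda'\}$ and $P_2$. These
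cycles avoid $\Sigma$ and are allowed in~\eqref{eq:inverse}. We have
$h\le\lambda'$ on $C_b$ and $h\ge\Lambda'$ on $C_w$. The strict separation
persists for nearby points and large $N$. As in the proof
of~\eqref{eq:frozen}, it gives $\pi_e\le Ce^{-cN}$ for all edges near $x$.
Compactness and a union bound finish the proof.
\end{proof}

Near $\Psi(t_0)$, for a regular point $t_0$, the masses of all values are
bounded below. The paths in Lemma~\ref{lem:local} can then be kept a fixed
distance from $\Sigma$. Using the contours of a nearby face costs only
$e^{CN(|\xi|+\eta^2)}$. So~\eqref{eq:frozen} holds for all $\xi$ up to a
small constant. With probability tending to one, no loop enters the region
$\xi\ge\xi_0$ in a fixed neighborhood of $\Psi(t_0)$.

\subsection{The global limit}

Fix $\varepsilon>0$. Choose regular points $t_1,\dots,t_m$ whose images cut
$\partial L$ into arcs of diameter less than $\varepsilon/4$. Given $r>0$,
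there is $\eta>0$ such that every connected set of diameter at least
$\varepsilon$ in the $\eta$-neighborhood of $\partial L$ comes within $r$
of some $\Psi(t_i)$. Choose a compact $\cK\subset\HH$ so large that, for
large $N$, $\Psi_N(\cK)$ contains all points of $L$ at distance at least
$\eta$ from $\partial L$.

Consider a loop of diameter at least $\varepsilon$ that misses
$\Psi_N(\cK)$. On the event of Lemma~\ref{lem:outside}, it comes within
$r$ of some $\Psi(t_i)$. Near that point it stays in $\xi<\xi_0$, with
probability tending to one. In the drawing attached to $t_i$, it therefore
makes two traversals of an annulus centered at $t_i$ with radii $C\sqrt r$
and $R$, where $R>0$ does not depend on $r$. By
Theorem~\ref{thm:general}(i) with $j=1$, the probability that such a loop
exists is at most $C\sqrt r+o(1)$. Choose $r$ so that $C\sqrt r$ is less
than $\varepsilon/4$.

Only finitely many loops of $\Psi(\CLE_4)$ have diameter at least
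$\varepsilon$. After enlarging $\cK$, all of them meet the interior of
$\Psi(\cK)$ with probability at least $1-\varepsilon/4$. Apply part~(i) on
a slightly larger compact set, with a smaller error, and use the locally
uniform convergence of $\Psi_N$ to $\Psi$. For large $N$ we obtain a
coupling in which $\mathcal L_N$ and $\Psi(\CLE_4)$ are
$\varepsilon$-matched on the whole square with probability at least
$1-\varepsilon$. This proves Theorem~\ref{thm:main}(ii). \qed

\end{document}
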